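\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\ot}{\otimes}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\GT}{GT^{\mathrm{alg}}}

\begin{document}

\title{Continuous parameters in braided tensor categories}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Drinfeld's theory of quasi-Hopf algebras \cite{Dr} explains the origin of the parameter of a quantum group. Braided formal deformations of a representation category are governed by an invariant symmetric tensor, and the Grothendieck-Teichm\"uller group rescales this tensor. Building on \cite{EK}, Etingof and Gelaki \cite{EG} used this action without a formal parameter. They placed every quasisymmetric category in a one-parameter family, and used the family to classify such categories. Their argument needs the pure braid groups to act unipotently. In a general braided category over $\CC$ the square of the braiding has eigenvalues other than $1$, and Drinfeld's series cannot be evaluated.

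Let us call the group generated by these eigenvalues the \emph{spectrum} of the category. For a finite tensor category it consists of roots of unity, by Vafa's theorem \cite{V,E}. For infinite categories it often has elements of infinite order, and in the familiar examples these can be varied freely. For certain fusion rules this follows from a complete classification \cite{KW,TW}. To our knowledge, however, no general result has excluded sporadic categories, which would exist, say, for $q=2$ and for no other value of $q$.

The goal of this paper is to prove that there are no such categories. We show that every braided tensor category with countable spectrum deforms in all directions allowed by the multiplicative relations among its eigenvalues. We also show that the classification of braided tensor categories of exponential growth with a given countable spectrum depends only on the isomorphism class of the spectrum as an abstract group. No semisimplicity is assumed, and the fusion rules need not be known.

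In Section 2 we consider the Grothendieck-Teichm\"uller group attached to the full proalgebraic completions of the braid groups. We prove that any injective homomorphism from a countable subgroup of $\CC^\times$ to $\CC^\times$ is induced by an element of this group. The elements are built from the Galois action on profinite braid groups, by passing to a limit over finite fields. In Section 3 we let this group act on braided categories and show that it preserves rigidity in the case of exponential growth. This gives the statement about classification. In Section 4 we construct the deformations. We deduce that Vafa's theorem holds for every category without infinitesimal deformations, and that the spectrum of a finitely presented category has finite rank. We also show that graded Hopf algebras deform together with the category.

The use of the cyclotomic character to control local monodromy goes back to Grothendieck's monodromy theorem. The closest results we know concern moduli of local systems on a single variety, and are due to Simpson \cite{S}, Budur and Wang \cite{BW}, and Esnault and Kerz \cite{EKe}. The action of the profinite Grothendieck-Teichm\"uller group on knots was studied by Furusho \cite{F}. Our proof of rigidity adapts an idea of Etingof and Penneys \cite{EP}.

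We do not obtain a list of all braided categories. The method of \cite{EG} reaches a symmetric category by sending the parameter to zero, whereas our transformations are all invertible (see Example \ref{sl2}).

\section{The proalgebraic Grothendieck-Teichm\"uller group}

\subsection{Operations}

Let $K$ be an algebraically closed field of characteristic zero.

\begin{definition}
An \emph{$n$-ary operation} $w$ over $K$ is a family of maps $w:(A^\times)^n\to A^\times$, one for each finite dimensional unital $K$-algebra $A$, which commutes with algebra homomorphisms and satisfies
$$
w(a_1b_1,\dots,a_nb_n)=w(a_1,\dots,a_n)\,w(b_1,\dots,b_n)
$$
whenever every $a_i$ commutes with every $b_j$.
\end{definition}

In other words, $w$ is a $K$-point of the proalgebraic completion of the free group of rank $n$. Clearly $w(1,\dots,1)=1$, and $w(a_1,\dots,a_n)$ lies in the subalgebra generated by the $a_i$. Moreover, if $\phi$ is an element of an $(A',A)$-bimodule, then
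\begin{equation}\label{inter}
a_i'\phi=\phi a_i\ \text{ for all } i\quad\Longrightarrow\quad w(a'_1,\dots,a'_n)\,\phi=\phi\, w(a_1,\dots,a_n).
\end{equation}
To see this, evaluate $w$ in the algebra $\{(a',a)\in A'\times A: a'\phi=\phi a\}$.

We write unary operations as exponents. We denote by $a=a_sa_u$ the multiplicative Jordan decomposition. If $a_s=\sum\gamma e_\gamma$ is the spectral decomposition and $\chi$ is a function on the eigenvalues, we put $\chi(a_s)=\sum\chi(\gamma)e_\gamma$.

\begin{lemma}\label{unary}
For every unary operation $\lambda$ there are a unique endomorphism $\chi$ of the group $K^\times$ and a unique $c\in K$ such that $a^\lambda=\chi(a_s)a_u^c$, where $a_u^c=\exp(c\log a_u)$.
\end{lemma}

\begin{proof}
We have $a^\lambda=a_s^\lambda a_u^\lambda$. The case $A=K$ defines $\chi$, and $a_s^\lambda=\chi(a_s)$ because $K[a_s]$ is a product of copies of $K$. The elements $(e^x)^\lambda\in K[x]/(x^N)$ define a power series $E(x)$ with $E(0)=1$ and $E(x+y)=E(x)E(y)$. Hence $E(x)=e^{cx}$ for some $c$.
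\end{proof}

\subsection{The group $\GT$}

Let $\sigma_i$ be the standard generators of the braid group, and let $x_{ij}=\sigma_{j-1}\cdots\sigma_{i+1}\sigma_i^2\sigma_{i+1}^{-1}\cdots\sigma_{j-1}^{-1}$ be the generators of the pure braid group $P_n$. Consider pairs $g=(m,f)$ of a unary and a binary operation, such that $f(x,y)=1$ for commuting $x,y$, and Drinfeld's equations hold:
\begin{gather}
f(x,y)f(y,x)=1,\label{gt1}\\
f(z,x)z^mf(y,z)y^mf(x,y)x^m=1\quad\text{if } xyz=1,\label{gt2}\\
\begin{split}
f(x_{12},x_{23}x_{24})&f(x_{13}x_{23},x_{34})\\
&=f(x_{23},x_{34})f(x_{12}x_{13},x_{24}x_{34})f(x_{12},x_{23}).
\end{split}\label{gt3}
\end{gather}
The last equation is required for every homomorphism $P_4\to A^\times$. Put $x^\lambda=x\cdot(x^m)^2$. As for the other completions in \cite[Section 4]{Dr}, these pairs form a monoid. The product $g_1g_2=(m,f)$ is given by
\begin{equation}\label{law}
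x^m=x^{m_2}(x^{\lambda_2})^{m_1},\qquad
f(x,y)=f_1\big(f_2\,x^{\lambda_2}f_2^{-1},\,y^{\lambda_2}\big)f_2,
\end{equation}
where $f_2=f_2(x,y)$.

\begin{definition}
We denote by $\GT(K)$ the group of invertible elements of this monoid. For $g\in\GT(K)$ we define $\chi_g$ and $c_g$ by $a^\lambda=\chi_g(a_s)a_u^{c_g}$.
\end{definition}

By (\ref{law}) we have $x^\lambda=(x^{\lambda_2})^{\lambda_1}$. So $g\mapsto(\chi_g,c_g)$ is a homomorphism
$$
\GT(K)\to \mathrm{Aut}(K^\times)\times K^\times,
$$
where $\mathrm{Aut}(K^\times)$ is the automorphism group of the abstract group $K^\times$.

Field automorphisms $\tau$ of $K$ act on $\GT(K)$. To evaluate $g^\tau$ in $A$, one evaluates $g$ in the ring $A$ with the scalars acting through $\tau$. Then
\begin{equation}\label{conj}
\chi_{g^\tau}=\tau\chi_g\tau^{-1},\qquad c_{g^\tau}=\tau(c_g).
\end{equation}

\subsection{Construction of elements of $\GT$}

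The profinite group $\widehat{GT}$ is defined by the same formulas, with $m\in\widehat\ZZ$ and with $f$ in the commutator subgroup of the free profinite group on $x,y$. There is a homomorphism $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)\to\widehat{GT}$ for which $\lambda=2m+1$ is the cyclotomic character (\cite[Section 4]{Dr}, \cite{I}). We will use only the following consequence:
\begin{equation}\label{surj}
\lambda:\widehat{GT}\to\widehat\ZZ^\times\ \text{ is surjective.}
\end{equation}

Let $F_1,F_2,\dots$ be finite fields whose characteristics tend to infinity. Let $K$ be the ultraproduct of their algebraic closures $\overline F_i$ with respect to a nonprincipal ultrafilter. It is an algebraically closed field of characteristic zero and of cardinality continuum.

\begin{lemma}\label{ultra}
Every sequence $g_i\in\widehat{GT}$ defines an element $g\in\GT(K)$, for which $\chi_g((x_i))=(x_i^{\lambda_i})$ and $c_g=(\lambda_i \bmod \mathrm{char}\,F_i)$.
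\end{lemma}

\begin{proof}
Let $A$ be a finite dimensional $K$-algebra. Lifting its structure constants, we write it as an ultraproduct of $\overline F_i$-algebras $A_i$ of the same dimension. A homomorphism between two such algebras lifts to homomorphisms for almost all $i$.

Every finitely generated subgroup of $A_i^\times$ is finite, so profinite words can be evaluated in $A_i^\times$. Hence a sequence of profinite words defines an operation, by componentwise evaluation. This construction respects products and substitution. Any finite set of relations among elements of $A^\times$ holds in $A_i^\times$ for almost all $i$, and $P_4$ is finitely presented. So (\ref{gt1})--(\ref{law}) pass to the ultraproduct, and the sequence $g_i^{-1}$ gives the inverse of $g$. To find $\chi_g$ and $c_g$, take $A=K$ and $A=K[x]/(x^2)$.
\end{proof}

We will choose the fields $F_i$ by means of the following lemma.

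\begin{lemma}\label{arith}
Let $R$ be a finitely generated subring of $\CC$. There is a number $D(R)$ with the following property. For every prime $n>D(R)$ and every nonzero $r\in R$, there is a homomorphism $\pi$ from $R$ to a finite field $F$ of characteristic greater than $n$, such that $\pi(r)\ne0$ and $n$ does not divide $|F^\times|$.
\end{lemma}

\begin{proof}
By Noether normalization, for some $N$ the ring $R[1/N]$ is a finite module, say with $d$ generators, over a polynomial ring $\ZZ[1/N][x_1,\dots,x_s]$. Put $D(R)=d+1$.

Since $r$ is integral over this polynomial ring, it divides a nonzero polynomial $Q$ in it. By Dirichlet's theorem there are arbitrarily large primes $p$ which are primitive roots modulo $n$. If $p$ is large enough, then $p>n$, $p\nmid N$, and $Q$ is nonzero at some point of $\mathbb F_p^s$. Let $F$ be the residue field of a maximal ideal of $R[1/N]$ above this point. The image of $r$ in $F$ is nonzero. Also $|F|=p^e$ with $e\le d<n-1$, so $n\nmid p^e-1$.
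\end{proof}

\begin{proposition}\label{generic}
Let $k\subset\CC$ be a countable subfield containing all roots of unity, and let $\nu\in\widehat\ZZ^\times$. There exists $g\in\GT(\CC)$ with the following properties.

(i) $\chi_g(\zeta)=\zeta^\nu$ for every root of unity $\zeta$.

(ii) If $\gamma_1,\dots,\gamma_l\in k^\times$ are distinct modulo roots of unity, then the numbers $c_g^{\,e}\chi_g(\gamma_j)$, $e\ge0$, $1\le j\le l$, are linearly independent over $k$.
\end{proposition}

\begin{proof}
Consider the expressions
$$
P(n)=\sum_{j=1}^lP_j(n)\gamma_j^n,
$$
where $l\ge1$, the $\gamma_j$ are as in (ii), and the $P_j$ are nonzero polynomials over $k$. By the Skolem-Mahler-Lech theorem \cite{L}, the set of positive integer zeros of $P$ is a union of a finite set and finitely many arithmetic progressions. No progression can occur, since the numbers $\gamma_j^M$ are distinct for every $M\ge1$. So $P$ has finitely many such zeros.

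Enumerate these expressions as $P^{(1)},P^{(2)},\dots$. Write $k$ as an increasing union of finitely generated rings $R_i$, where $R_i$ contains the coefficients and the numbers $\gamma_j^{\pm1}$ occurring in $P^{(1)},\dots,P^{(i)}$. By Dirichlet's theorem there is a prime $n_i>\max(i,D(R_i))$ such that
$$
n_i\equiv\nu\pmod{i!},\qquad r_i:=P^{(1)}(n_i)\cdots P^{(i)}(n_i)\ne0.
$$
Let $\pi_i:R_i\to F_i$ be given by Lemma \ref{arith} for $n_i$ and $r_i$.

Let $\lambda_i\in\widehat\ZZ^\times=\prod_\ell\ZZ_\ell^\times$ have component $1$ at $\ell=n_i$ and component $n_i$ at all other primes. Then $\lambda_i\equiv n_i$ modulo $|F_i^\times|$ and modulo $\mathrm{char}\,F_i$. Using (\ref{surj}), lift $\lambda_i$ to $g_i\in\widehat{GT}$, and let $g\in\GT(K)$ be the element given by Lemma \ref{ultra}.

The maps $\pi_i$ define an embedding $k\subset K$, and we have
$$
c_g=(n_i),\qquad \chi_g(\gamma)=(\pi_i(\gamma)^{n_i})\quad\text{for }\gamma\in k^\times.
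$$
This gives (i). It also gives $\sum_jP_j(c_g)\chi_g(\gamma_j)=(\pi_i(P(n_i)))$, which is nonzero for every $P$ by the choice of $\pi_i$. This is (ii). Finally, $K$ and $\CC$ are isomorphic over $k$, being algebraically closed of the same transcendence degree.
\end{proof}

\subsection{The action of $\GT$ on eigenvalues}

The following theorem is our first main result.

\begin{theorem}\label{main1}
Let $\Gamma\subset\CC^\times$ be a countable subgroup, $\chi:\Gamma\to\CC^\times$ an injective homomorphism, and $c\in\CC^\times$. Then there exists $g\in\GT(\CC)$ such that $\chi_g|_\Gamma=\chi$ and $c_g=c$.
\end{theorem}

\begin{proof}
Choose a countable field $k\subset\CC$ containing $\Gamma$, $\chi(\Gamma)$, $c$ and all roots of unity. Since $\chi$ is injective, there is $\nu\in\widehat\ZZ^\times$ with $\chi(\zeta)=\zeta^\nu$ on the torsion subgroup $\Gamma_{\rm tor}$. Let $g_1$ and $g_2$ be given by Proposition \ref{generic} for the exponents $\nu$ and $1$, respectively. Put
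$$
\phi_1=\chi_{g_1}|_\Gamma,\quad z_1=c_{g_1},\qquad
\phi_2=\chi_{g_2}\circ\chi,\quad z_2=c\,c_{g_2}.
$$

For $i=1,2$, the ring $S_i=k[z_i,\phi_i(\Gamma)]$ has the $k$-basis $z_i^e\phi_i(\gamma)$, where $e\ge0$ and $\gamma$ runs over representatives of $\Gamma/\Gamma_{\rm tor}$. For $i=2$ this uses the injectivity of $\chi$ again. The homomorphisms $\phi_1$ and $\phi_2$ agree on $\Gamma_{\rm tor}$ and map it into $k$. So the two bases have the same multiplication table, and there is a $k$-isomorphism $S_2\to S_1$ sending $z_2$ to $z_1$ and $\phi_2(\gamma)$ to $\phi_1(\gamma)$. As both rings are countable, it extends to an automorphism $\tau$ of $\CC$.

Put $g_3=g_2^\tau$. Since $\tau$ fixes $k$, formula (\ref{conj}) gives $\chi_{g_3}\circ\chi=\chi_{g_1}|_\Gamma$ and $c\,c_{g_3}=c_{g_1}$. Thus $g=g_3^{-1}g_1$ has the required properties.
\end{proof}

\section{Twists of braided tensor categories}

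By a \emph{tensor category} we mean a rigid $\CC$-linear abelian monoidal category with finite dimensional Hom spaces, objects of finite length, and $\End(\mathbf 1)=\CC$. Its tensor product is exact and its unit object is simple. It has \emph{exponential growth} if for each object $Y$ the length of $Y^{\ot n}$ is bounded by an exponential function of $n$. We denote the associativity constraint by $\alpha$, the braiding by $\beta$, and $\beta_{Y,X}\beta_{X,Y}$ by $\beta^2_{X,Y}$.

\subsection{Construction of twists}

In this subsection $\cC$ may be any $\CC$-linear braided monoidal category with finite dimensional Hom spaces. For $g=(m,f)\in\GT(\CC)$, let $\cC^g$ have the same underlying category, tensor product bifunctor and unit constraints as $\cC$, and put
\begin{equation}\label{twist}
\beta'=\beta\circ(\beta^2)^m,\qquad
\alpha'=\alpha\circ f\big(\beta^2\ot\id,\ \alpha^{-1}(\id\ot\beta^2)\alpha\big).
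\end{equation}
The operations are evaluated in $\End(X\ot Y)$ and $\End((X\ot Y)\ot Z)$.

\begin{proposition}\label{action}
(i) $\cC^g$ is a braided monoidal category, $(\cC^{g_2})^{g_1}=\cC^{g_1g_2}$, and
$$
(\beta')^2=\chi_g\big((\beta^2)_s\big)\,(\beta^2)_u^{c_g}.
$$

(ii) A linear braided monoidal functor $\cC\to\mathcal D$, strong or lax, is also a braided monoidal functor $\cC^g\to\mathcal D^g$, with the same structure morphisms.

(iii) A commutative algebra in $\cC$ is a commutative algebra in $\cC^g$, with the same product and unit.
\end{proposition}

\begin{proof}
(i) The morphisms $\alpha'$ and $\beta'$ are natural by (\ref{inter}). The triangle axiom holds since $f(1,1)=1$. Operations commute with conjugation by isomorphisms and with tensoring by an object, since these induce algebra homomorphisms. Also, $f(x,y)$ does not change when $x$ or $y$ is multiplied by an element commuting with both. So Drinfeld's computation \cite[Section 4]{Dr} applies. It reduces the hexagon axioms to (\ref{gt1}) and (\ref{gt2}), and the pentagon axiom to (\ref{gt3}).

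Since $\beta_{X,Y}$ intertwines $\beta^2_{X,Y}$ with $\beta^2_{Y,X}$, we have $(\beta')^2=(\beta^2)^\lambda$. Applying (\ref{twist}) twice gives (\ref{law}).

(ii) Let $F$ be the functor. The structure morphism $FX\ot FY\to F(X\ot Y)$ intertwines $\beta^2$ with $F(\beta^2)$. Likewise, the morphism $(FX\ot FY)\ot FZ\to F((X\ot Y)\ot Z)$ intertwines the two arguments of $f$ in $\mathcal D$ with the images under $F$ of those in $\cC$. Now apply (\ref{inter}).

(iii) A commutative algebra is a braided lax monoidal functor from the category with one object and endomorphism ring $\CC$. Twisting does not change that category.
\end{proof}

\subsection{Rigidity of twists}

The duality axioms involve the associativity constraint, and the operator $f$ in (\ref{twist}) need not be unipotent. So the rigidity of $\cC^g$ requires an argument. As in \cite{EP}, we will use the fact that $n!$ grows faster than any exponential function.

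\begin{proposition}\label{rigid}
If $\cC$ is a braided tensor category of exponential growth, then so is $\cC^g$.
\end{proposition}

\begin{proof}
For an object $V$, let $\ev_V:V^*\ot V\to\mathbf 1$ be its evaluation in $\cC$. The following facts involve only the abelian category and the bifunctor $\ot$, so they remain true in $\cC^g$.
\begin{enumerate}
\item[(a)] Every morphism $U\ot V\to\mathbf 1$ equals $\ev_V(u\ot\id)$ for a unique $u:U\to V^*$.
\item[(b)] If $b\in\End(V)$ is nonzero, then $\ev_V(\id\ot b)\ne0$.
\item[(c)] The functor $U\mapsto\Hom(U\ot V,V)$ is represented by an object isomorphic to $V\ot V^*$.
\end{enumerate}
From now on we work in $\cC^g$. We suppress its associativity constraint and denote its braiding by $\beta$. It suffices to show that every $Y\ne0$ has a left dual, since in a braided category this is also a right dual.

\emph{Step 1.} For $w\in S_n$, let $\sigma_w\in\End(Y^{\ot n})$ be the positive braid given by a reduced word for $w$. The dimension of $\End(Y^{\ot n})$ is at most the square of the length of $Y^{\ot n}$. So the $\sigma_w$ are linearly dependent for large $n$. Let $n\ge2$ be minimal with this property, and put $V=Y^{\ot(n-1)}$.

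Put $\rho_j=\sigma_{n-1}\sigma_{n-2}\cdots\sigma_j$ for $j<n$, and $\rho_n=1$. Every $\sigma_w$ has the form $\sigma_v\rho_j$ for a unique pair $(v,j)$ with $v\in S_{n-1}$. Thus a linear dependence takes the form $\sum_j(b_j\ot\id_Y)\rho_j=0$, where $b_j\in\End(V)$. By the minimality of $n$, not all $b_j$ vanish.

Let $j$ be the largest index with $b:=b_j\ne0$. The braid relations give $\rho_i\sigma_l=\sigma_{l-1}\rho_i$ for $i<l<n$. Hence for $i<j$,
$$
\rho_i\rho_j^{-1}=(\sigma_{j-1}^{-1}\cdots\sigma_{n-2}^{-1})\,\sigma_{n-1}\,(\sigma_{n-2}\cdots\sigma_i).
$$
Multiplying the dependence on the right by $\rho_j^{-1}$, we obtain
\begin{equation}\label{dep}
b\ot\id_Y=\sum_{i<j}(x_i\ot\id_Y)\,\sigma_{n-1}\,(y_i\ot\id_Y),\qquad x_i,y_i\in\End(V).
\end{equation}

\emph{Step 2.} Put $U=V^*\ot Y^{\ot(n-2)}$ and $W=U\ot Y=V^*\ot V$. The morphism $\phi=\ev_V(\id\ot b):W\to\mathbf 1$ is nonzero by (b), so it is an epimorphism. We claim that there is a morphism $\psi:W\to Y\ot Y^*$ such that
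\begin{equation}\label{loc}
\phi\ot\id_Y=(\id_Y\ot\ev_Y)(\psi\ot\id_Y).
\end{equation}

Indeed, put $e_i=\ev_V(\id\ot x_i):U\ot Y\to\mathbf 1$. By (a), $e_i=\ev_Y(u_i\ot\id_Y)$ for some $u_i:U\to Y^*$. Naturality of the braiding gives $(e_i\ot\id_Y)\beta_{Y,U\ot Y}=\id_Y\ot e_i$. By the hexagon axiom this means that
$$
(e_i\ot\id_Y)(\id_U\ot\beta_{Y,Y})=(\id_Y\ot e_i)(\beta_{Y,U}^{-1}\ot\id_Y).
$$
Now tensor (\ref{dep}) with $V^*$ on the left and compose with $\ev_V\ot\id_Y$. We get (\ref{loc}) with
$$
\psi=\sum_i(\id_Y\ot u_i)\,\beta_{Y,U}^{-1}\,(\id_{V^*}\ot y_i).
$$

\emph{Step 3.} Let $E$ represent the functor $\Hom(-\ot Y,Y)$, with universal morphism $\epsilon:E\ot Y\to Y$. Define $\kappa:Y\ot Y^*\to E$ by $\epsilon(\kappa\ot\id_Y)=\id_Y\ot\ev_Y$. By (\ref{loc}), the two morphisms
$$
\kappa\,(\epsilon\ot\id_{Y^*})(\id_E\ot\psi),\quad \id_E\ot\phi\ :\ E\ot W\to E
$$
correspond to the same morphism $E\ot W\ot Y\to Y$, so they are equal. The second one is an epimorphism, hence so is $\kappa$. By (c), the source and target of $\kappa$ have the same length. Thus $\kappa$ is an isomorphism.

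Therefore $\id_Y$ corresponds to a morphism $\eta:\mathbf 1\to Y\ot Y^*$ such that $(\id_Y\ot\ev_Y)(\eta\ot\id_Y)=\id_Y$. The endomorphism $z=(\ev_Y\ot\id_{Y^*})(\id_{Y^*}\ot\eta)$ of $Y^*$ then satisfies $\ev_Y(z\ot\id_Y)=\ev_Y$, so $z=\id$ by (a). Hence $(Y^*,\ev_Y,\eta)$ is a left dual of $Y$ in $\cC^g$.
\end{proof}

\subsection{Categories with a given spectrum}

\begin{definition}
The \emph{spectrum} $\Gamma(\cC)$ of a braided tensor category $\cC$ is the subgroup of $\CC^\times$ generated by the eigenvalues of $\beta^2_{X,Y}$ for all $X,Y\in\cC$.
\end{definition}

By exactness of the tensor product, it is enough to take $X$ and $Y$ simple. In particular, the spectrum is countable if $\cC$ is finitely $\ot$-generated.

Let $\mathbf{Br}(\Gamma)$ be the $2$-category of braided tensor categories of exponential growth with spectrum contained in $\Gamma$. Its $1$-morphisms are braided tensor functors, and its $2$-morphisms are monoidal natural transformations. Here is our second main result.

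\begin{theorem}\label{main2}
Let $\Gamma\subset\CC^\times$ be a countable subgroup, $\chi:\Gamma\to\CC^\times$ an injective homomorphism, and $c\in\CC^\times$. There is an isomorphism of $2$-categories
$$
\mathbf{Br}(\Gamma)\to\mathbf{Br}(\chi(\Gamma))
$$
which does not change the underlying $\CC$-linear abelian categories, the tensor product bifunctors, or the functors, and which replaces $\beta^2$ by $\chi((\beta^2)_s)(\beta^2)_u^c$.
\end{theorem}

\begin{proof}
Take $g$ as in Theorem \ref{main1}. By Propositions \ref{action} and \ref{rigid}, twisting by $g$ has the stated properties, and twisting by $g^{-1}$ is its inverse.
\end{proof}

Thus, for spectrum $\ZZ/N\times\ZZ^r$, the classification problem depends only on $N$ and $r$. If the spectrum is countable and torsion-free, one may always assume that it consists of positive real numbers.

\begin{corollary}\label{fusion}
Fix fusion rules of exponential growth on a countable set $I$, and numbers $\theta_i\in\CC^\times$, $i\in I$. Let $\chi$ be an injective homomorphism from the group generated by the $\theta_i$ to $\CC^\times$. Then the equivalence classes of semisimple ribbon categories with these fusion rules and twists $\theta_i$ are in bijection with those with the same fusion rules and twists $\chi(\theta_i)$.
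\end{corollary}

\begin{proof}
Let $\theta$ be a ribbon structure on $\cC$. The two factors in $\theta_{X\ot Y}=\beta^2(\theta_X\ot\theta_Y)$ commute, so $\theta^\lambda$ is a balancing on $\cC^g$. The ribbon condition $\ev(\theta_{X^*}\ot\id)=\ev(\id\ot\theta_X)$ passes to $\theta^\lambda$, as one sees on simple objects. Since $\cC$ and $\cC^g$ have the same evaluations, $\theta^\lambda$ is a ribbon structure. Now choose $g$ by Theorem \ref{main1}.
\end{proof}

\begin{example}\label{sl2}
Let $q$ not be a root of unity. The spectrum of the category of finite dimensional $U_q(\mathfrak{sl}_2)$-modules of type one is generated by $q$, which is the eigenvalue of $\beta^2$ on the three-dimensional summand of $\CC^2\ot\CC^2$. Theorem \ref{main2} replaces $q$ by any other number which is not a root of unity. On the other hand, no semisimple braided category with these fusion rules has a root of unity of order at least $3$ as this eigenvalue \cite{KW}. So the injectivity of $\chi$ cannot be dropped.
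\end{example}

\begin{remark}
Theorem \ref{main2} does not follow from conjugating the structure constants by an automorphism of $\CC$. Such a conjugation preserves all polynomial relations over $\mathbb Q$ among the eigenvalues, while $\chi$ may send $2$ to $3$ or to $\pi$.
\end{remark}

\section{Deformations}

In this section we make no assumption on growth.

\subsection{Construction of deformations}

Let $\hbar=(\hbar_1,\dots,\hbar_r)$ be formal variables. By a \emph{deformation} $\cC_\hbar$ of a braided tensor category $\cC$ we mean a braided monoidal category with the objects of $\cC$, morphism spaces $\Hom_\cC(X,Y)[[\hbar]]$, the same tensor product bifunctor, and constraints $\alpha_\hbar,\beta_\hbar$ congruent to $\alpha,\beta$ modulo $\hbar$. A deformation is automatically rigid, because the two zigzag morphisms of a dual pair are congruent to the identity and hence invertible.

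Our third main result says that $\cC$ deforms in every direction tangent to the group $\Hom(\Gamma(\cC),\CC^\times)$.

\begin{theorem}\label{main3}
Let $\cC$ be a braided tensor category with countable spectrum $\Gamma$, and let $h_1,\dots,h_r$ be homomorphisms from $\Gamma$ to the additive group $\CC$. Then $\cC$ has a deformation $\cC_\hbar$ in which
$$
\beta_\hbar^2=\beta^2\exp\Big(\sum_i\hbar_i\,h_i\big((\beta^2)_s\big)\Big).
$$
\end{theorem}

\begin{proof}
Choose a countable field $k\subset\CC$ containing $\Gamma$, all $h_i(\Gamma)$ and all roots of unity. Let $g$ be given by Proposition \ref{generic} with $\nu=1$, and put $c=c_g$.

The ring $k[c,\chi_g(\Gamma)]$ is free over $k[c]$, with basis $\chi_g(\gamma)$, where $\gamma$ runs over representatives of $\Gamma/\Gamma_{\rm tor}$. Since $h_i$ vanishes on $\Gamma_{\rm tor}$, this ring has a $k[c]$-linear derivation $D_i$ with
$$
D_i\chi_g(\gamma)=c\,h_i(\gamma)\chi_g(\gamma).
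$$
We are in characteristic zero, so $D_i$ extends to a derivation of $\CC$. Then
$$
\tau=\exp\Big(\sum_i\hbar_iD_i\Big):\CC\to\CC[[\hbar]]
$$
is a ring homomorphism congruent to the identity. Writing $h=\sum_i\hbar_ih_i$, we have
\begin{equation}\label{tau}
\tau|_{k[c]}=\id,\qquad \tau(\chi_g(\gamma))=\chi_g(\gamma)\,e^{c\,h(\gamma)}.
\end{equation}

Let $\Lambda=\CC[[\hbar]]/(\hbar_1,\dots,\hbar_r)^N$, and let $\cC\ot\Lambda$ be obtained from $\cC$ by tensoring its Hom spaces with $\Lambda$. This category has two $\CC$-linear structures: the standard one and the one given by $\tau$. Its Hom spaces are finite dimensional for both. Twist it by $g$ using the structure given by $\tau$. Then twist the result by $g^{-1}$ using the standard structure.

By Proposition \ref{action} we obtain a braided monoidal category. The construction is compatible with decreasing $N$, since operations commute with algebra homomorphisms. For $N=1$ it returns $\cC$. In the limit we therefore get a deformation $\cC_\hbar$.

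It remains to compute $\beta_\hbar^2$. Let $a=\beta^2_{X,Y}$. Its eigenvalues lie in $k$, so $a=a_sa_u$ is its Jordan decomposition for both linear structures. By (\ref{tau}), the first twist replaces $a$ by
$$
\chi_g(a_s)\cdot e^{c\,h(a_s)}a_u^c.
$$
For the standard structure, the first factor is semisimple and the second is unipotent, and they commute. So the second twist replaces this element by $a_s\,e^{h(a_s)}a_u$, as claimed.
\end{proof}

\subsection{Bounds on the spectrum}

Let us show that these deformations are nontrivial already in first order. Given $t_1,\dots,t_r\in\CC$, substitute $\hbar_i=t_i\varepsilon$, where $\varepsilon^2=0$. Denote the resulting category by $\cC_\varepsilon$, and put $h=\sum_it_ih_i$.

\begin{lemma}\label{nontriv}
Let $\cA\subset\cC$ be a full monoidal subcategory such that every simple object of $\cC$ is a subquotient of an object of $\cA$. If there is a $\CC$-linear braided monoidal functor $F:\cA\to\cC_\varepsilon$ which is the identity on objects, then $h=0$.
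\end{lemma}

\begin{proof}
Let $X,Y\in\cA$, and let $p$ be the minimal polynomial of $a=\beta^2_{X,Y}$. The square of the braiding in $\cC_\varepsilon$ is $a+\varepsilon a\,h(a_s)$. It is conjugate to $F(a)$, so it is annihilated by $p$. Hence $a\,h(a_s)p'(a)=0$.

For each eigenvalue $\gamma$ of $a$ we have $p'(a)e_\gamma\ne0$, since $\gamma$ has smaller multiplicity in $p'$ than in $p$. So $h(\gamma)=0$. By the assumption on $\cA$, these eigenvalues generate $\Gamma$.
\end{proof}

Taking $\cA=\cC$, we obtain a form of Vafa's theorem which allows infinitely many simple objects.

\begin{corollary}
Let $\cC$ be a braided tensor category with countable spectrum. If every first order deformation of $\cC$ is trivial, then all eigenvalues of $\beta^2$ are roots of unity.
\end{corollary}

Let us say that $\cC$ is \emph{finitely presented} if it has a subcategory $\cA$ as in Lemma \ref{nontriv} which is given, as a linear braided monoidal category, by finitely many generating objects, generating morphisms, and relations. Categories defined by finitely many skein relations are of this kind.

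\begin{corollary}
If $\cC$ is finitely presented, with relations $\rho_j:X_j\to Y_j$, then
$$
\dim_{\mathbb Q}\big(\Gamma(\cC)\ot_\ZZ\mathbb Q\big)\le\sum_j\dim\Hom_\cC(X_j,Y_j).
$$
\end{corollary}

\begin{proof}
The spectrum is countable, since $\cA$ has countably many isomorphism classes of objects. Suppose that there are linearly independent $h_1,\dots,h_r\in\Hom(\Gamma(\cC),\CC)$ with $r$ greater than the right hand side.

Map the free linear braided monoidal category on the given generators to $\cC_\hbar$, sending each generator to itself. The image of $\rho_j$ has the form $\sum_i\hbar_i\rho_{ji}$ plus terms of higher order, where $\rho_{ji}\in\Hom_\cC(X_j,Y_j)$. There are $t_i$, not all zero, with $\sum_it_i\rho_{ji}=0$ for all $j$. For these $t_i$ the functor to $\cC_\varepsilon$ factors through $\cA$. By Lemma \ref{nontriv} we get $\sum_it_ih_i=0$, a contradiction.
\end{proof}

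\subsection{Deformation of Hopf algebras}

Commutative algebras in $\cC$ remain commutative algebras in the category $\cC_\hbar$ of Theorem \ref{main3}, by Proposition \ref{action}(iii). For a Hopf algebra the structure morphisms have to change. To deform them we use the nerve construction of Pulmann and \v{S}evera \cite[Section 3]{PS}, as they do in the prounipotent setting.

Let $\mathsf{BrCom}$ be the strict braided monoidal category freely generated by a commutative algebra $\bullet$. Its objects are $\bullet^n$, $n\ge0$. Their theorem states that Hopf algebras $H$ with invertible antipode in a braided monoidal category $\mathcal D$ are equivalent to braided lax monoidal functors $N:\mathsf{BrCom}\to\mathcal D$ for which the canonical morphisms
\begin{equation}\label{nerve}
\mathbf 1\to N(\bullet^0)\to N(\bullet),\qquad N(\bullet^2)^{\ot(n-1)}\to N(\bullet^n)\quad(n\ge2)
\end{equation}
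are isomorphisms. Here $H=N(\bullet^2)$, and the Hopf structure is given by explicit formulas in terms of $N$.

\begin{theorem}\label{hopf}
Let $\cC_\hbar$ be the deformation constructed in Theorem \ref{main3}. Let $H=\bigoplus_{d\ge0}H_d$, $H_d\in\cC$, be a graded Hopf algebra with invertible antipode. Then the structure morphisms of $H$ lift to a graded Hopf algebra structure on the same objects $H_d$ in $\cC_\hbar$.
\end{theorem}

\begin{proof}
Let $\mathcal D$ be the category of $\ZZ_{\ge0}$-graded objects of $\cC$, and let $N:\mathsf{BrCom}\to\mathcal D$ be the nerve of $H$. The Hom spaces of $\mathcal D$ are products of finite dimensional spaces, and we give them the product of the discrete topologies.

Define a linear category $\cP$ with objects $\bullet^n$ as follows. The space $\Hom_\cP(\bullet^n,\bullet^{n'})$ is the closed linear span of the families
$$
\big(N(\id_{\bullet^a}\ot\phi\ot\id_{\bullet^b})\big)_{a,b}\ \in\ \prod_{a,b\ge0}\Hom_{\mathcal D}\big(N(\bullet^{a+n+b}),N(\bullet^{a+n'+b})\big),
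$$
where $\phi$ runs over the morphisms $\bullet^n\to\bullet^{n'}$ of $\mathsf{BrCom}$. Composition is componentwise, and tensoring with an identity morphism shifts the index $a$ or $b$. By continuity, $\cP$ is a braided monoidal category, and $N$ factors through the linear braided lax monoidal functor $\cP\to\mathcal D$ given by the component $a=b=0$.

The endomorphism algebras of $\cP$ and $\mathcal D$ are closed subalgebras of products of finite dimensional algebras. Operations can be evaluated in them componentwise. The value stays in the subalgebra, because this is true after projection to any finite set of factors. So Proposition \ref{action} holds for these categories, and we can apply to them the two twists from the proof of Theorem \ref{main3}. We get a braided lax monoidal functor $\cP_\hbar\to\mathcal D_\hbar$, where $\mathcal D_\hbar$ is the category of graded objects of $\cC_\hbar$.

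The object $\bullet$ is still a commutative algebra in $\cP_\hbar$, so it defines a braided monoidal functor $\mathsf{BrCom}\to\cP_\hbar$. The composite $N_\hbar:\mathsf{BrCom}\to\mathcal D_\hbar$ agrees with $N$ on objects and reduces to $N$ modulo $\hbar$. Hence the morphisms (\ref{nerve}) for $N_\hbar$ are isomorphisms. The corresponding Hopf algebra $N_\hbar(\bullet^2)$ is the required lift of $H$.
\end{proof}

\begin{remark}
We do not know whether Proposition \ref{rigid} holds without the assumption of exponential growth. This is the only place where growth was used. Without it, Theorem \ref{main1} still produces a braided monoidal category with the prescribed eigenvalues, whose rigidity we have not proved.
\end{remark}

\end{document}
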